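\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cE{{\cal E}}
\def\cG{{\cal G}}
\def\cS{{\cal S}}
\def\cU{{\cal U}}
\def\cX{{\cal X}}
\def\E{{\mathbb E}}
\def\eps{{\epsilon}}
\def\bu{\bullet}
\def\tr{{\rm Tr}\,}
\def\gap{{\rm gap}}
\def\tO{{\widetilde O}}
\def\tX{{\widetilde X}}
\def\hX{{\widehat X}}
\def\Sk{\mbox{\sc Sketch}}
\def\In{\mbox{\sc Incr}}

\title{The Matrix-Vector Complexity of Constrained Trace Norm Regression
and Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine, up to logarithmic factors, how many matrix-vector
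products are needed to solve trace norm constrained least squares problems with
linear side constraints and, more generally, semidefinite programs with bounded
trace. For normalized data, Nesterov's smoothing technique reaches accuracy
$\eps$ in $\tO(1/\eps)$ iterations, each requiring a full spectral
decomposition. The best bound known to us for methods that use only
matrix-vector products is $\tO(\eps^{-5/2})$. We give a randomized multiscale
variant of Nesterov's method that uses $\tO(\eps^{-3/2})$ products, runs in time
nearly linear in the size of the data, and returns a primal solution of rank
$\tO(1/\eps)$ together with a dual certificate. We then show that the exponent
$3/2$ is optimal. Every randomized algorithm that finds either a primal or a dual
$\eps$-optimal solution needs $\Omega(\eps^{-3/2})$ products.
\end{abstract}

\section{Introduction}

A multivariate linear model relates $q$ responses to $p$ predictors through
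$B=AU+E$. Here $A\in\Re^{l\times p}$ and $B\in\Re^{l\times q}$ hold the
observations, $U\in\Re^{p\times q}$ is the coefficient matrix, and $E$ is noise.
To estimate $U$ and reduce its rank in one step, Yuan et al.\ \cite{YELM}
proposed solving
\begin{equation}\label{fes}
\min_U\left\{\tfrac12\|B-AU\|_F^2:\ \|U\|_1\le M\right\},
\end{equation}
where $\|U\|_1$ is the trace norm. Lu, Monteiro and Yuan \cite{LMY} recast this
problem as a saddle point problem involving positive semidefinite matrices of
bounded trace. In their experiments, a variant of Nesterov's smooth method
\cite{Tseng} needed far less time and memory than an interior point method on
all but the smallest instance.

Two features limit the reach of their approach. It diagonalizes $A^TA$ and
computes a singular value decomposition at every iteration, which is out of the
question for very large sparse data. Also, as they point out, their change of
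variables does not accommodate further constraints on $U$, such as those in
\begin{equation}\label{cfes}
\min_U\left\{\tfrac12\|B-AU\|_F^2:\ \|U\|_1\le M,\ \ F_i\bu U\le f_i,\
i=1,\ldots,m-1\right\}.
\end{equation}
Both (\ref{fes}) and (\ref{cfes}) reduce to the problem
\begin{equation}\label{primal}
\min_{X\in\Delta^n}\ P(X):=C\bu X+\tfrac12\|\cB X\|^2+
\max_{1\le i\le m}(A_i\bu X-b_i),
\end{equation}
where $\Delta^n=\{X\succeq0:\tr X=1\}$, the matrices $C,A_i$ are symmetric of
order $n$, and $\cB$ is a linear map into a Euclidean space. Its dual is
\begin{equation}\label{dual}
\max_{y\in\Delta_m,\,w}\ D(y,w):=\lambda_{\min}(C+\cA^*y+\cB^*w)-b^Ty-
\tfrac12\|w\|^2,
\end{equation}
where $\Delta_m$ is the unit simplex and $\cA^*y=\sum_iy_iA_i$. For $\cB=0$,
these are the forms in which semidefinite feasibility and eigenvalue optimization
are usually presented to first-order methods. We measure the data by two given
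numbers $\omega\le G$ such that
\begin{equation}\label{scales}
\|A_i\|\le\omega\ \ \forall i,\qquad
\|\cB X\|^2\le\omega\|X\|_F^2\ \ \forall X,\qquad \|C\|\le G.
\end{equation}

For $\cB=0$, Nemirovski \cite{Nem} and Nesterov \cite{Nes} solve
(\ref{primal})--(\ref{dual}) to accuracy $\eps$ in $\tO(\omega/\eps)$ iterations,
each of which computes a dense matrix exponential. Much later work replaces this
step by matrix-vector products, through random sketches or extreme eigenvectors.
See Arora and Kale \cite{AK}, Baes et al.\ \cite{BBN}, Garber and Hazan
\cite{GH}, Allen-Zhu and Li \cite{AL}, Carmon et al.\ \cite{CDST} and, with a
Euclidean measure of infeasibility, Yurtsever et al.\ \cite{YTFUC}. When
$G=\omega=1$, the best bound we know of with logarithmic dependence on the
dimensions is $\tO(\eps^{-5/2})$ products; see \cite{CDST} and the comparison
given there. It corresponds to $\eps^{-2}$ Krylov computations of length
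$\eps^{-1/2}$, so the gain from smoothing is lost. If the maximum in
(\ref{primal}) is absent, the conditional gradient method (Hazan \cite{Haz},
Jaggi and Sulovsk\'y \cite{JS}) needs only $O(1/\eps)$ Krylov computations. Faster
rates are known under additional assumptions such as strict complementarity
(e.g., Ding et al.\ \cite{DFU}). We make no such assumptions.

Our goal is to find the true number of products. We show that it is
\begin{equation}\label{answer}
\frac{\omega}{\eps}\sqrt{\frac{G}{\eps}}
\end{equation}
up to logarithmic factors. Theorem \ref{main} gives an algorithm that attains
(\ref{answer}). It keeps the $\tO(\omega/\eps)$ iterations of the smoothing
technique and spends, on average, polylogarithmically many Krylov computations
per iteration. Theorem \ref{lower} shows that no randomized algorithm does better,
even if $\cB=0$ and only one of (\ref{primal}) and (\ref{dual}) is to be solved.
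Theorem \ref{lower-reg} gives the same lower bound for (\ref{fes}), for which
the conditional gradient method is therefore already optimal.

The algorithm estimates changes of the matrix exponential. A change over $\tau$
iterations is estimated from about $\tau$ random vectors with error $1/\tau$
relative to its size, and the method is designed so that its own potential
function pays for these errors at every scale $\tau$. Several earlier ideas enter.
The deflation that gives error $1/\tau$ in place of $1/\sqrt\tau$ is that of the
Hutch++ trace estimator of Meyer et al.\ \cite{MMMW}. Increments of traces are
estimated by Dharangutte and Musco \cite{DM} and, along a binary tree, by
Woodruff et al.\ \cite{WZZ}. Lee and Padmanabhan \cite{LP} use increments of
matrix exponentials for the MaxCut relaxation. Proximal steps with several
centers at dyadic time scales were used by Karmarkar et al.\ \cite{KOS} for
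matrix games. Our lower bounds use the conditioning argument for Wishart matrices
of Braverman et al.\ \cite{BHSW}, and the one for (\ref{fes}) is close to the
bound of Simchowitz et al.\ \cite{SER} for computing many eigenvectors.

The paper proceeds as follows. Subsection \ref{notation} fixes notation. Section
\ref{tech} develops the estimators for matrix exponentials. Section \ref{reform}
reduces (\ref{cfes}) to (\ref{primal}), and (\ref{primal}) to a family of smooth
problems. Section \ref{methods} describes the algorithm and bounds its
complexity, and Section \ref{lowerbounds} proves the lower bounds. Section
\ref{concl} contains concluding remarks, and the Appendix collects the facts on
Wishart matrices that we need.

\subsection{Notation}\label{notation}

We write $\cS^n$ for the symmetric matrices of order $n$, $X\bu Y=\tr X^TY$, and
$\cA X=(A_i\bu X)_{i=1}^m$. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and
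$\|\cdot\|_1$ are the operator, Frobenius and trace norms. For vectors,
$\|\cdot\|$ is the Euclidean norm, and $e$ is the vector of ones. A Gaussian
matrix has independent $N(0,1)$ entries. For a differentiable convex function
$f$, let
\[
l_f(u';u)=f(u)+\langle\nabla f(u),u'-u\rangle,\qquad d_f(u';u)=f(u')-l_f(u';u).
\]
For $H\in\cS^n$ and $X,X'\in\Delta^n$, let
\[
\varphi(H)=\log\tr\exp(H),\qquad \cX(H)=\frac{\exp(H)}{\tr\exp(H)},\qquad
\rho(X,X')=\|X^{1/2}-X'^{1/2}\|_F\le\sqrt2 .
\]

A \emph{product} is the computation of $(tC+\cA^*y+\cB^*w)x$ for a chosen scalar
$t$ and vectors $y,w,x$. A \emph{rank-one evaluation} is the computation of
$\cA(xx^T)$ and $\cB(xx^T)$. Arithmetic is exact. A point is $\eps$-optimal if it
is feasible and its value is within $\eps$ of the optimum. We assume $m,n\ge2$,
repeating an affine function in (\ref{primal}) if necessary. The letter $c$
denotes a positive absolute constant that may change from one occurrence to the
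next, whereas $c_0,c_1,\ldots$ are fixed absolute constants. The symbol $\tO$
hides a fixed power of $\log(mnG/(\eps\delta))$, where $\delta$ is the failure
probability.

\section{Some results on matrix exponentials}\label{tech}

In this section, we construct low-rank random estimates of $\cX(H)$ and of
$\cX(H')-\cX(H)$. We begin with some standard inequalities.

\begin{lemma}\label{basic}
The following statements hold:
\begin{itemize}
\item[a)] for all $s,t>0$,
\[
(\sqrt s-\sqrt t)^2\le s\log(s/t)-s+t\le
c\,\max\{1,\log(s/t)\}\,(\sqrt s-\sqrt t)^2;
\]
\item[b)] if $X=\cX(H)$ and $X'=\cX(H')$, then $\nabla\varphi(H)=X$ and
\[
\tfrac14\|X-X'\|_1^2\le\rho(X,X')^2\le d_\varphi(H';H)\le\tfrac12\|H-H'\|^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The first inequality in (a) follows from $\log(s/t)\ge2(1-\sqrt{t/s})$. For the
second, the ratio $(r\log r-r+1)/(\sqrt r-1)^2$ extends continuously to
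$[0,\infty)$ and is asymptotic to $\log r$.

The gradient formula and the last inequality in (b) are in \cite{Nes}. The first
inequality follows from $R^2-R'^2=R(R-R')+(R-R')R'$. Let $(s_i,x_i)$ and
$(t_j,x_j')$ be the eigenpairs of $X$ and $X'$. Then
\[
d_\varphi(H';H)=X\bu(\log X-\log X')=\sum_{i,j}(x_i^Tx'_j)^2
\big(s_i\log(s_i/t_j)-s_i+t_j\big),
\]
and by (a) this is at least
$\sum_{i,j}(x_i^Tx'_j)^2(\sqrt{s_i}-\sqrt{t_j})^2=\rho(X,X')^2$.
\end{proof}

In the next two results, we assume that $\|A_i\|\le1$ for all $i$. We fix
$\beta\ge1$ and an integer $L$, larger than a suitable absolute constant, such
that $m,n,\beta\le e^{L/10}$, and we put $\nu=e^{-L}$. For an integer $k\ge L^2$,
define the norm
\[
\|Y\|_{(k)}=\max\Big\{|\tr Y|,\ \max_i|A_i\bu Y|,\ \|Y\|_F/\sqrt k\Big\}
\le\|Y\|_1 .
\]

\begin{lemma}\label{identity}
Let $Q$ have orthonormal columns, let $\Pi=I-QQ^T$, and let
\[
\Theta=QQ^T+\Pi\Omega\Omega^T\Pi/k,
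\]
where $\Omega$ is an $n\times k$ Gaussian matrix. Let $S,Y\in\cS^n$ be fixed,
with $\|S\|_F\le2$ and $\|S\Pi\|\le c/\sqrt k$. Then $\E\Theta=I$ and, for
$s=6L$,
\[
\big(\E|Y\bu(\Theta-I)|^s\big)^{1/s}\le\frac{cL\|Y\|_F}{\sqrt k},\qquad
\big(\E\|S(\Theta-I)Y\|_{(k)}^s\big)^{1/s}\le\frac{cL\|Y\|_F}{k}.
\]
\end{lemma}

\begin{proof}
We have $\Theta-I=\Pi(\Omega\Omega^T/k-I)\Pi$. For every square matrix $Z$, the
variable $\tr Z(\Theta-I)$ therefore has mean zero and variance at most
$2\|\Pi Z\Pi\|_F^2/k$. For $Z=YA_iS$ and $Z=YS$, we have
$\|\Pi Z\Pi\|_F\le c\|Y\|_F/\sqrt k$. Also, if $x$ is a Gaussian vector, then
\[
\E\|S(\Theta-I)Y\|_F^2\le\E\big[\|S\Pi x\|^2\|Y\Pi x\|^2\big]/k\le
3\|S\|_F^2\|Y\|_F^2/k .
\]
Each of the $m+2$ terms defining $\|S(\Theta-I)Y\|_{(k)}$ thus has root mean
square at most $c\|Y\|_F/k$. By Gaussian hypercontractivity \cite{Jan}, the $s$th
moment norm of a polynomial of degree two with values in a Euclidean space is at
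most $s$ times its root mean square. Taking the maximum of the terms costs a
factor $(m+2)^{1/s}\le2$.
\end{proof}

The main point of the following result is that the error in (b) is proportional
both to $1/k$ and to the distance between the two matrices.

\begin{proposition}\label{sketch}
There are randomized procedures $\Sk(H,k)$ and $\In(H,H',k)$ with the following
properties. Let $\|H\|,\|H'\|\le\beta$, $X=\cX(H)$ and $X'=\cX(H')$. For each
call, there is an event $\cE$ of probability at least $1-\nu$ such that:
\begin{itemize}
\item[a)] on $\cE$, $\Sk$ returns a matrix $\tX\in\Delta^n$ with
\[
\|\tX-X\|_{(k)}\le cL/k+\nu^2,\qquad -\tX\bu\log X\le cL;
\]
\item[b)] $\In$ returns a symmetric matrix $X'-X+Z$ with
\[
\|Z\|_{(k)}\le cL\,\rho(X,X')/k+\nu^2\ \mbox{ on }\cE,\qquad
\|\E[Z\,{\bf 1}_{\cE}]\|_{(k)}\le\nu^2 .
\]
\end{itemize}
Each procedure multiplies $O(L^2k\sqrt\beta)$ vectors by $H$ or $H'$. Its output
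is a linear combination of $O(k)$ matrices $xx^T$, with nonnegative coefficients
in case (a).
\end{proposition}

\begin{proof}
We first replace the exponentials by polynomials. With probability at least
$1-\nu^2$, the Lanczos method applied to $H+\beta I$ from a random start yields
$\hat\lambda\in[\lambda_{\max}(H),\lambda_{\max}(H)+1]$ in $O(L\sqrt\beta)$ steps
\cite{KW}. There is an explicit polynomial $\pi$ of degree $O(L\sqrt\beta)$ with
$|\pi(t)-e^{t/2}|\le\nu^4$ on $[-2\beta-1,0]$ (\cite[Theorem 4.1]{SV}). Let $R$ be
$\pi(H-\hat\lambda I)$ divided by its Frobenius norm. Then
$\|R-X^{1/2}\|_F\le\nu^3$. Define $R'$ in the same way, and put
$r=\|R-R'\|_F\le\rho(X,X')+2\nu^3$.

We next normalize and deflate. Draw an $n\times k$ Gaussian matrix $\Omega_0$ and
set
\[
S=\sqrt k\,R/\|R\Omega_0\|_F,\qquad S'=\sqrt k\,R'/\|R'\Omega_0\|_F .
\]
The unknown Frobenius norms cancel, so we can multiply by $S$ and $S'$. With
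probability at least $1-\nu^2$, the quantity $\|Y\Omega_0\|_F^2/k$ is within a
factor $1\pm1/10$ of $\|Y\|_F^2$ for $Y=R$, $R'$ and $R-R'$. In that case
\[
|1-\tr S^2|\le\tfrac14,\qquad|1-\tr S'^2|\le\tfrac14,\qquad\|S-S'\|_F\le cr .
\]
If $4k\ge n$, let $Q=I$. Otherwise, draw an $n\times2k$ Gaussian matrix
$\Omega_1$, and let $Q$ have $4k$ orthonormal columns whose span contains the
columns of $S\Omega_1$ and $S'\Omega_1$. By \cite[Theorem 10.8]{HMT}, with
probability at least $1-ce^{-k}$,
\[
\|S\Pi\|\le c\big(\sigma_{k+1}(S)+\|S\|_F/\sqrt k\big)\le c/\sqrt k,
\]
and likewise for $S'$. We include all these events in $\cE$ and condition on the
choices made so far.

Let $\Theta_0,\ldots,\Theta_{2L}$ be independent copies of $\Theta$, and let
$N_j=S\Theta_jS$ and $N'_j=S'\Theta_jS'$. Write $N=(N_0,\ldots,N_{2L})$,
$\bar N=(S^2,\ldots,S^2)$ and $\eta=N-\bar N$, and similarly with primes. We
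measure such tuples by the maximum $|\cdot|$ of the norms $\|\cdot\|_{(k)}$ of
their entries. Since
\[
\eta'_j-\eta_j=S'(\Theta_j-I)(S'-S)+(S'-S)(\Theta_j-I)S,
\]
Lemma \ref{identity} and Markov's inequality show that, outside an event of
probability $cL\nu^6$,
\begin{equation}\label{etas}
|\eta|,\,|\eta'|\le cL/k,\qquad|\eta'-\eta|\le cLr/k .
\end{equation}
We add (\ref{etas}) to $\cE$. Note also that $|\bar N'-\bar N|\le cr$.

a) Return $\tX=N_0/\tr N_0$. The first bound follows from (\ref{etas}) and
$S^2/\tr S^2=R^2$. The matrix $Y=S(-\log X)S$ is positive semidefinite, and
$\tr Y\le cL$ because $-X\bu\log X\le\log n$ and $\|\log X\|\le2\beta+\log n$. By
Lemma \ref{identity} and $k\ge L^2$, we have $Y\bu\Theta_0\le c\,\tr Y$ outside an
event of probability $\nu^6$. Adding this to $\cE$ gives the second bound.

b) Return $\Psi(N')-\Psi(N)$, where
\[
\Psi(N)=N_0\sum_{i=0}^{2L}\prod_{j=1}^i(1-\tr N_j).
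\]
By independence,
$\E\Psi(N)=\Psi(\bar N)=[1-(1-\tr S^2)^{2L+1}]R^2$, which is within $\nu^2/4$ of
$X$ in trace norm. The same holds with primes. On the convex set where
$\|N_0\|_{(k)}\le2$ and $|1-\tr N_j|\le1/2$ for all $j$, the first two derivatives
of $\Psi$ are bounded by $c\sum_i(i+1)^22^{-i}\le c$. This set contains
$N,N',\bar N,\bar N'$ on $\cE$. Hence the matrix
\begin{align*}
Z_0&:=\Psi(N')-\Psi(\bar N')-\Psi(N)+\Psi(\bar N)\\
&=\int_0^1\big(D\Psi(\bar N'+t\eta')\eta'-D\Psi(\bar N+t\eta)\eta\big)\,dt
\end{align*}
satisfies
$\|Z_0\|_{(k)}\le c|\eta'-\eta|+c(|\bar N'-\bar N|+|\eta'-\eta|)|\eta|\le cLr/k$
on $\cE$. Since $\|Z-Z_0\|_{(k)}\le\nu^2/2$, the first bound follows. Finally,
$\E Z_0=0$, and $\E\|Z_0\|_{(k)}^2\le c$ by independence, since
$\E(1-\tr N_j)^2\le1/4$. By the Cauchy--Schwarz inequality, discarding the event
on which (\ref{etas}) fails changes $\E Z_0$ by at most $c\sqrt L\nu^3$. This
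proves the second bound.

The matrix $N_j$ is available in factored form after $S$ has been applied to
$O(k)$ vectors, which gives the stated costs.
\end{proof}

The last result of this section compares the increments of a sequence along a
binary tree with its average increments. For an integer $s\ge1$, let $\tau(s)$ be
the largest power of two dividing $s$.

\begin{lemma}\label{chain}
Let $T=2^{J-1}$, and let $R_t$, $t\le T$, be matrices with $R_t=R_0$ for $t\le0$.
For $\tau=1,2,4,\ldots,T$, put
$Q_\tau=\tau^{-1}\sum_{t=1}^T\|R_t-R_{t-\tau}\|_F^2$. Then
\[
\sum_{s=1}^T\|R_s-R_{s-\tau(s)}\|_F^2\le J^2\sum_\tau Q_\tau .
\]
\end{lemma}

\begin{proof}
Let $\bar R_\sigma(s)$ be the mean of $R_{s-\sigma+1},\ldots,R_s$, and let
$Y_\sigma(s)=\bar R_\sigma(s)-\bar R_\sigma(s-\sigma)$. Since
$\bar R_\sigma(s)-\bar R_{2\sigma}(s)=Y_\sigma(s)/2$, we have
\[
R_s-R_{s-\tau}=Y_\tau(s)+\tfrac12\sum_{\sigma<\tau}
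\big(Y_\sigma(s)-Y_\sigma(s-\tau)\big),
\]
where $\sigma$ runs over powers of two. Let $s\le T$ run over the multiples of
$\tau$. For $\sigma\le\tau$ the windows $(s-\sigma,s]$ are disjoint, so Jensen's
inequality gives $\sum_s\|Y_\sigma(s)\|_F^2\le Q_\sigma$. By the triangle
inequality,
$\sum_s\|R_s-R_{s-\tau}\|_F^2\le(\sum_\sigma\sqrt{Q_\sigma})^2\le
J\sum_\sigma Q_\sigma$. Now sum over the $J$ values of $\tau$.
\end{proof}

\section{Problem reformulations}\label{reform}

This section has two parts. The first brings the regression problems to the form
(\ref{primal}) and normalizes the data. The second introduces the smooth problems
to which the algorithm is applied.

\subsection{Problem simplification}\label{simplify}

For $Y\in\Re^{p\times q}$, let
$\cG(Y)=\left(\begin{smallmatrix}0&Y^T\\Y&0\end{smallmatrix}\right)$. Put $n=p+q$,
and let $U(X)=2MX_{21}$, where $X_{21}$ is the lower left $p\times q$ block of
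$X\in\cS^n$. The next reduction combines those of \cite{JS} and \cite{LMY}.

\begin{proposition}\label{reduce}
Suppose that $\|\bar U\|_1\le M$ and $s:=\min_i(f_i-F_i\bu\bar U)>0$, and let
$\gamma=\|B-A\bar U\|_F^2/(2s)$. Consider (\ref{primal}) with
\[
C=-M\cG(A^TB),\quad\cB X=AU(X),\quad A_i=\gamma M\cG(F_i),\quad
b_i=\gamma f_i\quad(i<m),
\]
and $A_m=0$, $b_m=0$. Then (\ref{scales}) holds with
\begin{equation}\label{regscales}
\omega=\max\big\{2M^2\|A\|^2,\ \gamma M\max_i\|F_i\|\big\},\qquad
G=\max\{\omega,\ M\|A^TB\|\}.
\end{equation}
If $X$ is $\eps$-optimal for (\ref{primal}) and
$\theta=\max\{0,\max_i(F_i\bu U(X)-f_i)\}/s$, then
$(U(X)+\theta\bar U)/(1+\theta)$ is $\eps$-optimal for (\ref{cfes}).
\end{proposition}

\begin{proof}
By considering extreme points, we see that $U(\cdot)$ maps $\Delta^n$ onto
$\{\|U\|_1\le M\}$. Moreover, $Y\bu U(X)=M\cG(Y)\bu X$, $\|\cG(Y)\|=\|Y\|$ and
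$\|U(X)\|_F^2\le2M^2\|X\|_F^2$, which gives (\ref{regscales}). Let $\psi$ and
$\psi^*$ be the objective function and the optimal value of (\ref{cfes}). Up to a
constant, $P(X)=\psi(U(X))+\theta\psi(\bar U)$, so this quantity is at most
$\psi^*+\eps$. The stated point is feasible, and by convexity its value is at most
$(\psi^*+\eps)/(1+\theta)\le\psi^*+\eps$.
\end{proof}

Dividing $P$, $G$ and $\eps$ by $\omega$, we assume in all the proofs below that
$\omega=1$. We subtract $\min_ib_i$ from all the $b_i$. An index with $b_i>2$ then
never attains the maximum in (\ref{primal}), and we delete it and set $y_i=0$.
Thus we may assume for the algorithm that $b\in[0,2]^m$.

\subsection{Smooth dual reformulations}

Fix $\mu\in(0,1]$. Let $\cU$ be the set of pairs $u=(y,w)$ with $y\in\Delta_m$. We
use the norm $\|u\|^2=\|y\|_1^2+\|w\|^2$ and its dual norm $\|\cdot\|_*$. Define
\[
H(u)=-(C+\cA^*y+\sqrt\mu\,\cB^*w)/\mu,\qquad X(u)=\cX(H(u)),
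\]
and abbreviate $\rho(X(u),X(u'))$ to $\rho(u,u')$. Let
\[
f(u)=\varphi(H(u))+b^Ty/\mu,\qquad h(u)=\sum_iy_i\log y_i+\tfrac12\|w\|^2 .
\]
Then $d_h(u';u)\ge\frac12\|u'-u\|^2$ by Pinsker's inequality, and
\[
\nabla f(u)=g(X(u)),\quad\mbox{where}\quad
g(X):=(b-\cA X,\ -\sqrt\mu\,\cB X)/\mu .
\]
Lemma \ref{basic}(b) gives
\begin{equation}\label{smooth}
\rho(u,u')^2\le d_f(u';u)\le\|u'-u\|^2/\mu^2,\qquad
\|\nabla f(u)-\nabla f(u')\|_*\le3\rho(u,u')/\mu .
\end{equation}

We cannot afford to compute $\nabla f$ to high accuracy. Instead, we absorb the
error of an estimate into the objective function. For a linear functional $\xi$,
let $F_\xi(u)=f(u)+\langle\xi,u\rangle+h(u)$, let $u_\xi$ minimize $F_\xi$ over
$\cU$, and let $\gap_\xi(u)=F_\xi(u)-F_\xi(u_\xi)$.

\begin{lemma}\label{gaps}
For all $u\in\cU$ and all $\xi,\zeta$, the following statements hold:
\begin{itemize}
\item[a)] $\gap_\xi(u)=d_f(u;u_\xi)+d_h(u;u_\xi)\ge
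\rho(u,u_\xi)^2+\frac12\|u-u_\xi\|^2$;
\item[b)] $\gap_{\xi+\zeta}(u)\le2\,\gap_\xi(u)+\|\zeta\|_*^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Because of the entropy term, $u_\xi$ lies in the relative interior of $\cU$. The
derivative of $F_\xi$ along $\cU$ vanishes there, which gives (a). For every
$u'\in\cU$, statement (a) gives
\begin{align*}
F_{\xi+\zeta}(u)-F_{\xi+\zeta}(u')&\le\gap_\xi(u)-\tfrac12\|u'-u_\xi\|^2+
\|\zeta\|_*(\|u-u_\xi\|+\|u'-u_\xi\|)\\
&\le\gap_\xi(u)+\tfrac12\|u-u_\xi\|^2+\|\zeta\|_*^2,
\end{align*}
and a second use of (a) gives (b).
\end{proof}

We now show that it is enough to minimize $F_\xi$ accurately for some bounded
$\xi$, which need not be known.

\begin{theorem}\label{certify}
Suppose that $\|\xi\|_*\le1$, that $u=(y,w)\in\cU$ satisfies
$\gap_\xi(u)\le\mu^2$, and that $\tX\in\Delta^n$ satisfies
$\|g(\tX)-\nabla f(u)\|_*\le1$. Then
\[
P(\tX)-D(y,\sqrt\mu\,w)\le\mu\big(-\tX\bu\log X(u)+\log m+c\big).
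\]
\end{theorem}

\begin{proof}
Let $r=\cA\tX-b$ and $H=H(u)$. The left-hand side equals
\[
\mu\big[\lambda_{\max}(H)-H\bu\tX\big]+\big[\max_ir_i-y^Tr\big]+
\tfrac12\|\cB\tX-\sqrt\mu\,w\|^2 .
\]
The first term is at most $-\mu\tX\bu\log X(u)$, since
$\lambda_{\max}(H)\le\varphi(H)$. Write $u_\xi=(y^*,w^*)$. By Lemma \ref{gaps}(a)
and (\ref{smooth}), we have $\|u-u_\xi\|\le\sqrt2\mu$ and
$\|g(\tX)-\nabla f(u_\xi)-\xi\|_*\le5$. Optimality of $u_\xi$ means that
$\nabla f(u_\xi)+\xi=-(\log y^*+te,\,w^*)$ for some scalar $t$. Therefore
\[
\|r/\mu-\log y^*-te\|_\infty\le5,\qquad\|\cB\tX/\sqrt\mu-w^*\|\le5 .
\]
The first inequality gives $\max_ir_i-(y^*)^Tr\le\mu(\log m+10)$, and replacing
$y^*$ by $y$ costs at most $c\mu$ because $\|r\|_\infty\le3$. The second
inequality bounds the last term by $c\mu$.
\end{proof}

\section{Numerical methods}\label{methods}

Subsection \ref{stage-sec} describes one stage of the method and shows that it
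reduces the gap by a constant factor. Subsection \ref{impl} assembles the stages
and counts the work. Given $\eps\in(0,1]$ and $\delta\in(0,1)$, we set
\[
L=\Big\lceil c_0\log\frac{mnG}{\eps\delta}\Big\rceil,\quad\nu=e^{-L},\quad
\mu=\frac{\eps}{L^2},\quad\alpha=\frac{L^6}{\mu},\quad\beta=\frac{LG}{\mu},
\]
and let $T=2^{J-1}$ be the power of two in $[L^3\alpha,2L^3\alpha)$. We take $c_0$
large enough that $L$ exceeds any absolute constant required below, that $J\le L$,
and that $m,n,\beta,L^2T,1/\delta\le e^{L/10}$. We write
\[
\Sk_\tau(u)=\Sk(H(u),L^2\tau),\qquad\In_\tau(u,u')=\In(H(u),H(u'),L^2\tau).
\]
Every call uses fresh randomness.

\subsection{A multiscale variant of Nesterov's smooth method}\label{stage-sec}

In this subsection, sums over $\tau$ run over $1,2,4,\ldots,T$. Let
$a_\tau=\alpha/\tau$ and $a=1+\sum_\tau a_\tau$. A stage takes a point $u_0$ and an
estimate $\hX_0$ of $X(u_0)$, and returns a new pair of the same kind.

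\bigskip
\noindent{\bf One stage of the multiscale algorithm:}\\[4pt]
Let $u_0=(y_0,w_0)\in\cU$ and $\hX_0\in\cS^n$ be given. For $t\le0$, set
$u_t=\bar u_t=u_0$ and $v_t=((1-\nu)y_0+\nu e/m,\ w_0)$. For $t=1,\ldots,T$:
\begin{itemize}
\item[1)] Set $u_t=\big(v_{t-1}+\sum_\tau a_\tau\bar u_{t-\tau}\big)/a$.
\item[2)] Set $\hX_t=\hX_{t-\tau(t)}+\In_{\tau(t)}(u_{t-\tau(t)},u_t)$.
\item[3)] Set $v_t={\rm argmin}\big\{\langle g(\hX_t),v\rangle+h(v)+
\sum_\tau a_\tau d_h(v;v_{t-\tau}):\ v\in\cU\big\}$.
\item[4)] Set $\bar u_t=\big(v_t+\sum_\tau a_\tau\bar u_{t-\tau}\big)/a$.
\end{itemize}
Return $u_+=T^{-1}\sum_{t=1}^T\bar u_t$ and $\hX_+=\hX_0+\In_T(u_0,u_+)$.\\
{\bf end}
\bigskip

With exact gradients and the single delay $\tau=1$, this is a standard
accelerated method of the kind studied in \cite{Tseng}. The longer delays cost
only a factor $J$, and they produce the negative terms that cancel the errors of
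step 2.

We analyze an \emph{idealized run}, in which the output of a call is replaced by
the exact matrix it estimates whenever the event $\cE$ of Proposition
\ref{sketch} fails. We check in Subsection \ref{impl} that
$\|H(u)\|\le\beta$ in all calls. An error $Z$ in a call with $k=L^2\tau$ changes
$g$ by a vector $\zeta$ that is linear in $Z$ and satisfies
$\|\zeta\|_*\le(1+\sqrt{\mu k})\|Z\|_{(k)}/\mu$. For $\tau\le T$,
\[
\tau\cdot\frac{1+\sqrt{\mu k}}{\mu}\cdot\frac{cL}{k}\le
\frac{c}{L\mu}+c\sqrt{\frac T\mu}\le\frac{cL^{9/2}}{\mu}\le\frac{\alpha}{2L}.
\]
Hence, in the idealized run, the error of $\In_\tau(u,u')$ satisfies
\begin{equation}\label{noise}
\|\zeta\|_*\le\frac{\alpha}{2L\tau}\,\rho(u,u')+\nu,\qquad
\|\E[\zeta\mid\mbox{past}]\|_*\le\nu .
\end{equation}
The first bound also holds for $\Sk_\tau$, with $1$ in place of $\rho(u,u')$.

\begin{theorem}\label{stage}
Let $\xi=g(\hX_0)-\nabla f(u_0)$ and $\xi_+=g(\hX_+)-\nabla f(u_+)$. If all calls
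in the stage satisfy (\ref{noise}), then, conditionally on its input,
\[
\E\,\gap_{\xi_+}(u_+)\le\tfrac13\,\gap_\xi(u_0)+cL\nu .
\]
\end{theorem}

\begin{proof}
Write $u^*=u_\xi$ and $f_\xi=f+\langle\xi,\cdot\rangle$, and define
\[
e_t=g(\hX_t)-\nabla f_\xi(u_t),\qquad
\phi_t=\gap_\xi(\bar u_t)+d_h(u^*;v_t).
\]
Note that $e_0=0$. By step 4,
\[
af_\xi(\bar u_t)=l_{f_\xi}(v_t;u_t)+\sum_\tau a_\tau\big[f_\xi(\bar u_{t-\tau})
-d_f(\bar u_{t-\tau};u_t)\big]+a\,d_f(\bar u_t;u_t),
\]
and $ah(\bar u_t)\le h(v_t)+\sum_\tau a_\tau h(\bar u_{t-\tau})$. The function
minimized in step 3 is $ah$ plus an affine function, so its value at $u^*$
exceeds its minimum by $a\,d_h(u^*;v_t)$. Together with
$l_{f_\xi}(u^*;u_t)\le f_\xi(u^*)$, this gives
\begin{align*}
l_{f_\xi}(v_t;u_t)+h(v_t)\le{}&F_\xi(u^*)+\sum_\tau a_\tau
\big[d_h(u^*;v_{t-\tau})-d_h(v_t;v_{t-\tau})\big]\\
&-a\,d_h(u^*;v_t)-\langle e_t,v_t-u^*\rangle .
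\end{align*}
Combining these three relations, we obtain
\begin{equation}\label{onestep}
a\phi_t\le\sum_\tau a_\tau\Big[\phi_{t-\tau}-d_f(\bar u_{t-\tau};u_t)-
\tfrac12\|v_t-v_{t-\tau}\|^2\Big]+a\,d_f(\bar u_t;u_t)-
\langle e_t,v_t-u^*\rangle .
\end{equation}

We now sum (\ref{onestep}) over $t=1,\ldots,T$. By (\ref{smooth}) and the triangle
inequality for $\rho$,
\[
d_f(\bar u_{t-\tau};u_t)\ge\tfrac12\rho(u_t,u_{t-\tau})^2-
d_f(\bar u_{t-\tau};u_{t-\tau}),
\]
and the last term vanishes for $t\le\tau$. The total coefficient of
$d_f(\bar u_t;u_t)$ is thus at most $2a$. Since
$\bar u_t-u_t=(v_t-v_{t-1})/a$ and $a\ge\alpha\ge3/\mu$, we have
\[
2a\,d_f(\bar u_t;u_t)\le\frac{2}{a\mu^2}\|v_t-v_{t-1}\|^2\le
\frac{a_1}{4}\|v_t-v_{t-1}\|^2 .
\]
Also, $\sum_t\phi_{t-\tau}\le\tau\phi_0+\sum_t\phi_t$. Let $Q_\tau$ be as in Lemma
\ref{chain} with $R_t=X(u_t)^{1/2}$. We conclude that
\begin{equation}\label{summed}
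\sum_t\phi_t\le\alpha J\phi_0-\frac\alpha2\sum_\tau Q_\tau-
\sum_\tau\frac{a_\tau}{4}\sum_t\|v_t-v_{t-\tau}\|^2-
\sum_t\langle e_t,v_t-u^*\rangle .
\end{equation}

We next bound the last sum. Let $\zeta_s$ be the error of the call made in
iteration $s$. Then $e_t=e_{t-\tau(t)}+\zeta_t$, so $e_t$ is the sum of the
$\zeta_s$ for which $t$ belongs to
$I_s:=\{t\le T:\ s\le t<s+\tau(s)\}$. For $t\in I_s$ and $\tau=\tau(s)$,
\begin{equation}\label{split}
-\langle\zeta_s,v_t-u^*\rangle\le\frac{a_\tau}{4}\|v_t-v_{t-\tau}\|^2+
\frac{\|\zeta_s\|_*^2}{a_\tau}-\langle\zeta_s,v_{t-\tau}-u^*\rangle .
\end{equation}
We sum the three terms on the right separately over $s$ and $t\in I_s$.

The intervals $I_s$ with a given value of $\tau(s)$ are disjoint. The first terms
are therefore cancelled by the double sum in (\ref{summed}).

By (\ref{noise}), Lemma \ref{chain} and $J\le L$, the second terms add up to at
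most
\[
\sum_s\frac{\tau(s)^2}{\alpha}\|\zeta_s\|_*^2\le
\frac{\alpha}{2L^2}\sum_s\rho(u_s,u_{s-\tau(s)})^2+2T^3\nu^2\le
\frac\alpha2\sum_\tau Q_\tau+\nu .
\]

In the third term we have $t-\tau<s$, so $v_{t-\tau}$ is determined before
$\zeta_s$ is drawn. By (\ref{noise}), its expectation is at most
$\nu\E\|v_{t-\tau}-u^*\|\le\nu(1+\E\phi_{t-\tau})$. These bounds add up to at most
$\nu J(T+T\phi_0+\sum_t\E\phi_t)$.

Substituting in (\ref{summed}), and using $T\ge L^3\alpha$ and the convexity of
$F_\xi$, we get
\[
\E\,\gap_\xi(u_+)\le\frac1T\sum_t\E\phi_t\le\frac{c\,\phi_0}{L^2}+cL\nu .
\]
The simplex part of $v_0$ has entries at least $\nu/m$ and is within $2\nu$ of
$y_0$ in the $\ell_1$ norm. Writing $u^*=(y^*,w^*)$ and using both inequalities of
Lemma \ref{basic}(a), we find
\[
d_h(u^*;v_0)\le cL\big(\|\sqrt{y^*}-\sqrt{y_0}\|^2+\nu\big)+
\tfrac12\|w^*-w_0\|^2\le cL\big(d_h(u_0;u^*)+\nu\big).
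\]
By Lemma \ref{gaps}(a), it follows that $\phi_0\le cL(\gap_\xi(u_0)+\nu)$, and
hence
\begin{equation}\label{contract}
\E\,\gap_\xi(u_+)\le(c/L)\,\gap_\xi(u_0)+cL\nu .
\end{equation}

Finally, $\xi_+-\xi$ is the error of the call $\In_T(u_0,u_+)$. Lemma
\ref{gaps}(a) gives $\rho(u_0,u_+)^2\le2\,\gap_\xi(u_0)+2\,\gap_\xi(u_+)$, so
(\ref{noise}) implies
\[
\|\xi_+-\xi\|_*^2\le L^{-8}\big(\gap_\xi(u_0)+\gap_\xi(u_+)\big)+2\nu^2 .
\]
The theorem follows from this inequality, (\ref{contract}) and Lemma
\ref{gaps}(b).
\end{proof}

\subsection{Implementation details and complexity for
(\ref{primal})--(\ref{dual})}\label{impl}

The complete method is as follows.

\bigskip
\noindent{\bf Multiscale algorithm:}
\begin{itemize}
\item[1)] Set $u=(e/m,0)$ and $\hX=\Sk_T(u)$.
\item[2)] Repeat $L$ times: replace $(u,\hX)$ by the output of one stage.
\item[3)] With $u=(y,w)$, return $\tX=\Sk_T(u)$ and the dual point
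$(y,\sqrt\mu\,w)$.
\end{itemize}
{\bf end}
\bigskip

The subproblem in step 3 of a stage has a closed-form solution. If
$v_t=(y^t,w^t)$, then
\begin{equation}\label{closed}
y^t\propto\exp\Big(\frac1a\Big[\frac{\cA\hX_t-b}{\mu}+
\sum_\tau a_\tau\log y^{t-\tau}\Big]\Big),\qquad
w^t=\frac1a\Big[\frac{\cB\hX_t}{\sqrt\mu}+\sum_\tau a_\tau w^{t-\tau}\Big].
\end{equation}
Only $\cA\hX_t$ and $\cB\hX_t$ are needed, and they are updated by rank-one
evaluations. We now state the main result, restoring the scale $\omega$.

\begin{theorem}\label{main}
Assume (\ref{scales}), and let $0<\eps\le\omega$ and $0<\delta<1$. With
probability at least $1-\delta$, the multiscale algorithm returns a matrix
$X=VV^T\in\Delta^n$, where $V$ has $\tO(\omega/\eps)$ columns, and a dual feasible
point $(y,w)$ such that $P(X)-D(y,w)\le\eps$. It performs $\tO(\omega/\eps)$
iterations and rank-one evaluations, and
\[
\tO\left(\frac\omega\eps\sqrt{\frac G\eps}\,\right)
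\]
products.
\end{theorem}

\begin{proof}
Let $\omega=1$ and consider the idealized run. We first show by induction that
$\|H(u)\|\le\beta$ in every call. As long as this holds, Proposition \ref{sketch}
shows that a call with parameter $\tau$ has an error of Frobenius norm at most
$c/\sqrt\tau$. The error of any estimate $\hX$ is a sum of at most $L+1$ errors
with $\tau=T$ and of errors with distinct values of $\tau$. Thus $\|\hX\|_F\le c$.
By (\ref{closed}), the second component of every iterate has the form
$\cB Z/\sqrt\mu$, where $Z$ is a convex combination of $0$ and earlier estimates.
Hence $\|H(u)\|\le(G+1+c)/\mu\le\beta$ in the next call as well.

Let $\xi=g(\hX)-\nabla f(u)$ for the current pair in the outer loop. This vector is
a sum of at most $L+1$ errors with $\tau=T$, so (\ref{noise}) gives
$\|\xi\|_*\le(L+1)(L^{-4}+\nu)\le1$. The initial point minimizes $h$, so initially
$\gap_\xi(u)\le\frac12\|g(\hX)\|_*^2\le c/\mu^2$. By Theorem \ref{stage}, the final
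pair satisfies
\[
\E\,\gap_\xi(u)\le c\,3^{-L}/\mu^2+cL\nu\le\delta\mu^2/2 .
\]
Thus $\gap_\xi(u)\le\mu^2$ with probability at least $1-\delta/2$. The final sketch
satisfies $\|g(\tX)-\nabla f(u)\|_*\le1$ and $-\tX\bu\log X(u)\le cL$. Theorem
\ref{certify} then bounds the duality gap by $cL\mu\le\eps$. There are $L(T+1)+2$
calls, so the actual and idealized runs differ with probability at most
$(L(T+1)+2)\nu\le\delta/2$.

Since $\sum_{t\le T}\tau(t)\le JT$, the parameters $k$ of all calls add up to
$O(L^4T)=\tO(1/\eps)$. The counts follow from Proposition \ref{sketch} and
$\beta=\tO(G/\eps)$.
\end{proof}

The work done besides the products does not change the order of the bound.

\begin{corollary}\label{time}
Let $N$ be the number of nonzero entries in $C$, $A_1,\ldots,A_m$ and the matrix of
$\cB$, plus $m+n$. Then the solutions in Theorem \ref{main} can be computed in
$\tO\big(N(\omega/\eps)\sqrt{G/\eps}\big)$ operations. If only classical matrix
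multiplication is used, then $\tO(n\omega^2/\eps^2)$ operations are added.
\end{corollary}

\begin{proof}
After zero rows of $\cB$ are dropped, a product, a rank-one evaluation, and steps
1, 3 and 4 each cost $\tO(N)$. What remains in a call is to compute $Q$ and to
apply $\Pi$ to $O(Lk)$ vectors, and this is needed only if $4k<n$. If matrices of
order $k$ can be multiplied in $O(k^\theta)$ operations, this costs
$\tO(nk^{\theta-1})$ \cite{DDH}. Summing over the calls gives
$\tO(nT^{\theta-1})$. We may take $\theta=3$, or $\theta=5/2$ by \cite{CW}.
\end{proof}

We next express the bound in terms of the regression data.

\begin{corollary}\label{regression}
Under the assumptions of Proposition \ref{reduce}, let $\omega$ and $G$ be given by
(\ref{regscales}), and let $\eps\le\omega$. With probability at least $1-\delta$,
an $\eps$-optimal solution of (\ref{cfes}) is found using
$\tO((\omega/\eps)\sqrt{G/\eps})$ multiplications of a vector by $A$, $B$, a linear
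combination of the $F_i$, or their transposes, and $\tO(\omega/\eps)$ evaluations
of the constraints at rank-one matrices.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the problem in Proposition \ref{reduce}. Represent each
$w=\cB Z/\sqrt\mu$ by the coefficients of $Z$ with respect to the rank-one matrices
generated so far. Then
$C+\sqrt\mu\,\cB^*w=M\cG(A^T(AU(Z)-B))$, and this matrix is applied to a vector
with a constant number of multiplications by $A$, $B$ and their transposes.
\end{proof}

In this representation, applying $U(Z)$ to a vector takes
$\tO((p+q)\omega/\eps)$ further operations, as it does in the conditional gradient
method. No assumption on the rank or conditioning of $A$ is needed.

\section{Lower complexity bounds}\label{lowerbounds}

In this section, we show that the number of products in Theorem \ref{main} cannot
be improved by more than a polylogarithmic factor. Algorithms may be randomized
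and adaptive, and may compute without limit between products. The instances have
dimensions polynomial in $G/\eps$.

Let $d$ be a large power of two, let $G\ge1$, and put
\[
r=\lceil8\sqrt G\,d^{3/2}\rceil,\qquad W=\Omega^T\Omega/r,\qquad
K=E_0^TW^{-1}E_0,
\]
where $\Omega$ is an $(r+d)\times r$ Gaussian matrix and $E_0$ consists of the
first $d$ columns of the identity of order $r$. We show in the Appendix that $K$
cannot be estimated well from $r/2$ products with $W$. The next proof builds a
semidefinite program whose primal and dual solutions both reveal $K$.

\begin{theorem}\label{lower}
There is an absolute constant $c_1>0$ with the following property. For all
$G\ge\omega$ and $0<\eps\le c_1\omega$, there are $n$, $m$, $b$ and matrices $A_i$
with $\|A_i\|\le\omega$ such that the following holds for $\cB=0$. Suppose that an
algorithm accesses $C$ through products only and, for every $C$ with $\|C\|\le G$,
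returns an $\eps$-optimal solution of (\ref{primal}) with probability at least
$2/3$. Then it makes at least
\[
c_1\,\frac\omega\eps\sqrt{\frac G\eps}
\]
products in the worst case. The same holds with (\ref{dual}) in place of
(\ref{primal}).
\end{theorem}

\begin{proof}
Let $\omega=1$. We use blocks of orders $d$, $r$ and $1$, so $n=d+r+1$, and we
identify a matrix of order $d$ with its extension by zeros. With $\gamma=G/8$ and
$\theta=(d/r)^{3/2}$, let
\[
C=\gamma\begin{pmatrix}0&-\theta E_0^T&0\\-\theta E_0&W&0\\0&0&0\end{pmatrix},
\quad V=\begin{pmatrix}I\\\theta W^{-1}E_0\\0\end{pmatrix},\quad
\Xi=\begin{pmatrix}-\theta W^{-1}E_0&I&0\end{pmatrix},
\]
and $Y^*=\gamma\theta^2K$. Then
\[
C+Y^*=\gamma\,\Xi^TW\Xi\succeq0,\qquad\Xi V=0 .
\]
On the event in Lemma \ref{typical}, we have $\|C\|\le G$, $\|Y^*\|\le1/(2d)$ and
\[
\|V\|_F^2\le d+\theta^2\|W^{-1}\|\,\tr K\le d/(2c_2)
\]
for a small absolute constant $c_2$. We work on this event.

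Multiply each of the $d$ cyclic shift matrices of order $d$ by each of the $d$
diagonal matrices formed from the columns of a Hadamard matrix. This gives $d^2$
orthogonal matrices $O$ that are pairwise orthogonal for the trace inner product.
Let the $m=2d^2$ affine functions in (\ref{primal}) be $\pm O\bu Z(X)$, where
$Z(X)=X_{11}-c_2I/d$. Thus $A_i=\pm(O+O^T)/2$ and $b_i=\pm c_2\tr O/d$, and these do
not depend on $W$. If $v(X)$ denotes the maximum of these functions, then
$\|Z(X)\|_F^2\le d\,v(X)^2$, and so $\|Z(X)\|_1\le d\,v(X)$. With
$P^*=-c_2\tr Y^*/d$, it follows that
\begin{equation}\label{growth}
P(X)-P^*=(C+Y^*)\bu X-Y^*\bu Z(X)+v(X)\ge(C+Y^*)\bu X+v(X)/2 .
\end{equation}
Let $X^*$ be $c_2VV^T/d$ with its last diagonal entry raised so that the trace is
one. That entry is at least $1/2$. We have $Z(X^*)=0$ and $P(X^*)=P^*$, so $P^*$ is
the optimal value of (\ref{primal}). By the minimax theorem, it is also the optimal
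value of (\ref{dual}).

Suppose that $X$ is $\eps$-optimal for (\ref{primal}). By (\ref{growth}), we have
$\gamma\|W^{1/2}\Xi X^{1/2}\|_F^2\le\eps$ and $\|Z(X)\|_1\le2\eps d$. The first $d$
columns of $\gamma\theta E_0^T\Xi X$ form the matrix
$\gamma\theta E_0^TX_{21}-Y^*X_{11}$, whose trace norm is therefore at most
\[
\|\sqrt\gamma\,\theta E_0^TW^{-1/2}\|\;\|\sqrt\gamma\,W^{1/2}\Xi X^{1/2}\|_F\;
\|X^{1/2}\|_F\le\sqrt{\eps\|Y^*\|}.
\]
Hence $Y:=(d/c_2)\gamma\theta E_0^TX_{21}$ satisfies
\begin{equation}\label{estimate}
\|Y-Y^*\|_1\le c\,(\sqrt{\eps d}+\eps d).
\end{equation}

Suppose instead that $y$ is $\eps$-optimal for (\ref{dual}). Put $Y=\cA^*y$ and
$s=-\lambda_{\min}(C+Y)\ge0$. Then
\[
(C+Y+sI)\bu X^*=s+c_2\,\tr(Y-Y^*)/d=P^*-D(y,0)\le\eps .
\]
Since $C+Y+sI\succeq0$ and the last diagonal entry of $X^*$ is at least $1/2$, we
get $s\le2\eps$. We also get $\tr(Y-Y^*)\le\eps d/c_2$. Moreover,
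\[
Y-Y^*+sV^TV=V^T(C+Y+sI)V\succeq0 .
\]
Thus $\|Y-Y^*\|_1\le\tr(Y-Y^*)+2s\|V\|_F^2\le c\,\eps d$, and (\ref{estimate})
holds again.

In both cases, $Y$ is computed from the output of the algorithm alone. Since
$\gamma\theta^2r=\gamma d^3/r^2$ is bounded below by a positive constant, the matrix
$\widehat K=Y/(\gamma\theta^2)$ satisfies
$\|\widehat K-K\|_1\le c\,r(\sqrt{\eps d}+\eps d)$. Choose $d$ to be the largest
power of two for which this is at most $c_3r$, where $c_3$ is the constant of
Lemma \ref{hard}. Then $d$ is of order $1/\eps$, and it is as large as we wish if
$c_1$ is small. The estimate succeeds with probability at least $1/2$, and a
product with $C$ can be simulated by one product with $W$. By Lemma \ref{hard}, the
algorithm makes more than $r/2\ge c_1\sqrt G\,\eps^{-3/2}$ products.
\end{proof}

The quadratic term alone forces the same number of products. We state this for
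the simplest design; other values of $M$ and $\|A\|$ follow by scaling.

\begin{theorem}\label{lower-reg}
There is an absolute constant $c_4>0$ with the following property. Let $G\ge1$ and
$0<\eps\le c_4$. Suppose that an algorithm accesses $B$ only by multiplying vectors
by $B$ and $B^T$, and that for every square $B$ with $\|B\|\le G$ it returns, with
probability at least $2/3$, an $\eps$-optimal solution of (\ref{fes}) with $A=I$
and $M=1$. Then it makes at least $c_4\sqrt G\,\eps^{-3/2}$ multiplications in the
worst case.
\end{theorem}

\begin{proof}
Let $d$ be the largest power of two not exceeding $1/\eps$, and let $B=G(I-W/5)$.
On the event in Lemma \ref{typical}, we have $0\preceq B\preceq GI$. Up to a
constant, the objective function is $\psi(U)=\frac12\|U\|_F^2+G-B\bu U$. Let $U$ be
$1/d$ times the projection onto the eigenvectors of the $d$ smallest eigenvalues of
$W$. Then $\psi(U)\le c/d$. Every $\eps$-optimal $U$ therefore satisfies
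$\psi(U)\le c_5/d$ for some $c_5\ge1$.

Let $U=\sum_i\sigma_ix_iz_i^T$ be a singular value decomposition of such a matrix.
Since $x_i^TBz_i\le(x_i^TBx_i+z_i^TBz_i)/2$, we obtain
\[
\tfrac12\sum_i\sigma_i^2+G\Big(1-\sum_i\sigma_i\Big)+
\frac G{10}\sum_i\sigma_i\,x_i^TWx_i\le\frac{c_5}{d}.
\]
For large $d$ this gives $\sum_i\sigma_i\ge3/4$. Call $i$ good if
$\sigma_i\le8c_5/d$ and $x_i^TWx_i\le40c_5/(Gd)$. The indices violating either
condition carry weight at most $1/4$, so the good indices carry weight at least
$1/4$.

Suppose that the algorithm makes at most $k$ multiplications. If its output is
feasible, we continue by querying each $x_i$ with probability
$\min\{1,d\sigma_i\}$. This adds at most $d$ queries in expectation. If the
algorithm succeeded, the expected number of good indices queried is at least
$d/(32c_5)$. Let $W_j$ be the compression of $W$ to the span of all the queries.
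The $x_i$ are orthonormal, so $\tr W_j^{-1}\ge\sum1/(x_i^TWx_i)$, where the sum is
over the queried indices. Lemma \ref{wishart}(b) now gives
$cGd^2\le r(k+d)/(d-1)$. Hence $k\ge c\sqrt G\,d^{3/2}-d$, which proves the theorem.
\end{proof}

\section{Concluding remarks}\label{concl}

We have shown that $(\omega/\eps)\sqrt{G/\eps}$ products are necessary and, up to
logarithmic factors, sufficient for semidefinite programs of the form
(\ref{primal}). For trace norm regression, this means that polynomially many
linear side constraints, whose penalty has the same scale as the loss, increase
the number of products by only a polylogarithmic factor.

The results concern worst-case complexity in exact arithmetic. We have not tried to
reduce the powers of $L$, and the parameters of Section \ref{methods} would need to
be tuned before the method could be used in practice. Two questions remain open.
Theorem \ref{lower} applies to algorithms that return a solution, and the optimal
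value alone might be cheaper to estimate. Also, some problems, such as the MaxCut
relaxation, have a value of $\omega$ that grows with $n$ when written as
(\ref{primal}). They would require a different geometry for the dual variable.

\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Here we prove the facts about $W$ and $K$ used in Section \ref{lowerbounds}. Note
that $r\ge8d$. Let ${\cal W}_k(s)$ be the law of $\Omega^T\Omega$ for an $s\times k$
Gaussian matrix $\Omega$. We use two classical facts \cite{Mui}. If
$Z\sim{\cal W}_k(k+d)$, then $\E Z^{-1}=I/(d-1)$. If, in addition, $O$ is a fixed
matrix with $j$ orthonormal columns, then $(O^TZ^{-1}O)^{-1}\sim{\cal W}_j(j+d)$.

\begin{lemma}\label{typical}
With probability tending to one as $d\to\infty$, uniformly in $G$, we have
$\|W\|\le5$, $\|K\|\le6r/d$ and $\|W^{-1}\|\le c(r/d)^2$, and the $d$ smallest
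eigenvalues of $W$ are at most $c(d/r)^2$.
\end{lemma}

\begin{proof}
For $s\ge k$, the singular values of an $s\times k$ Gaussian matrix lie within
$\sqrt k+t$ of $\sqrt s$ with probability at least $1-2e^{-t^2/2}$. This gives the
first two bounds, since $rK^{-1}\sim{\cal W}_d(2d)$. By
\cite[Proposition 10.4]{HMT}, the pseudoinverse of $\Omega$ has norm at most
$c\sqrt{r+d}/d$ with probability at least $1-e^{-d}$, which gives the third. For
the last, complete $\Omega$ to a square Gaussian matrix. By interlacing, the $d$th
smallest singular value of $\Omega$ is at most the $2d$th smallest of the square
matrix. By Szarek \cite{Sza}, the latter is at most $cd/\sqrt r$ with probability
tending to one.
\end{proof}

Now consider an algorithm that multiplies vectors by $W$. We may assume that its
queries are orthonormal. Let $V_j$ hold the first $j$ of them, and define
\[
W_j=V_j^TWV_j,\qquad\Pi_j=I-WV_jW_j^{-1}V_j^T,\qquad W_j'=\Pi_jW .
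\]
The matrices $W_j$ and $\Pi_j$ are known after $j$ queries. We regard the Schur
complement $W_j'$ as an operator on the orthogonal complement $V_j^\perp$ of the
queries, which is the range of $\Pi_j$. Block inversion gives
\begin{equation}\label{block}
W^{-1}=V_jW_j^{-1}V_j^T+\Pi_j^T(W_j')^{-1}\Pi_j .
\end{equation}
Part (a) of the next lemma is the rectangular form of an observation in
\cite{BHSW}.

\begin{lemma}\label{wishart}
The following statements hold:
\begin{itemize}
\item[a)] given the first $j$ queries and answers,
$rW_j'\sim{\cal W}_{r-j}(r-j+d)$. If $x$ is the next query, then
$\Pi_{j+1}=(I-(x+z)x^T)\Pi_j$, where $z$ is distributed as a Gaussian vector in
$V_{j+1}^\perp$ divided by an independent $\chi_{r-j+d}$ variable;
\item[b)] if the algorithm stops after a possibly random number $j$ of queries,
then $\E\,\tr W_j^{-1}\le r\,\E j/(d-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
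a) We use induction on $j$. Given the past, observing $Wx$ is equivalent to
observing $W_j'x$. In an orthonormal basis of $V_j^\perp$ starting with $x$, write
$rW_j'$ as the Gram matrix of a Gaussian matrix $(g,\Omega')$. Then
$rW_j'x=\|g\|^2(x+z)$ with $z=\Omega'^Tg/\|g\|^2$, which has the stated law. One
step of Gaussian elimination gives the formula for $\Pi_{j+1}$ and
$rW_{j+1}'=\Omega'^T(I-gg^T/\|g\|^2)\Omega'$. This matrix is independent of
$(g,\Omega'^Tg)$ and has the required law.

b) Since $\Pi_j$ is the identity on $V_j^\perp$, (\ref{block}) gives
$\tr W^{-1}\ge\tr W_j^{-1}+\tr(W_j')^{-1}$. Now use $\E\,\tr W^{-1}=r^2/(d-1)$ and,
by (a), $\E\,\tr(W_j')^{-1}=r(r-\E j)/(d-1)$.
\end{proof}

\begin{lemma}\label{hard}
There is an absolute constant $c_3>0$ such that, for all large $d$, any estimate
$\widehat K$ computed from at most $r/2$ products with $W$ satisfies
$\|\widehat K-K\|_1\le c_3r$ with probability at most $1/4$.
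\end{lemma}

\begin{proof}
Let $E_j=\Pi_jE_0$ and $S_j=E_j^TE_j$, so that $S_0=I$. By (\ref{block}), $K$ is the
sum of a known matrix and $E_j^T(W_j')^{-1}E_j$. We first show that $S_j$ keeps
many eigenvalues of constant size. Fix $j<r/2$, condition on the past, and let $x$
and $z$ be as in Lemma \ref{wishart}(a). Since $\E z=0$ and
$\E\|z\|^2=(r-j-1)/(r-j+d-2)\le1$, we have $\E\,\tr S_{j+1}\le\tr S_j$.

Choose an orthonormal basis of the range of $E_j$ in which $d-1$ vectors are
orthogonal to $x$. The last vector has the form
$x\cos\vartheta+x'\sin\vartheta$, where $x'$ is a unit vector orthogonal to $x$ and
to the others. The map $I-(x+z)x^T$ fixes the first $d-1$ vectors and sends the
last to $x'\sin\vartheta-z\cos\vartheta$. Let $z'$ be the component of $z$
orthogonal to the first $d-1$ vectors. It is spherically symmetric in a space of
dimension $r-j-d\ge3r/8$ that contains $x'$. Thus
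\[
\frac{\det S_{j+1}}{\det S_j}=\|x'\sin\vartheta-z'\cos\vartheta\|^2=
(\sin^2\vartheta+\|z'\|^2\cos^2\vartheta)(1+\kappa t),
\]
where $t=x'^Tz'/\|z'\|$ and $\kappa\in[-1,1]$ depends only on $\|z'\|$ and
$\vartheta$. In particular, $E_{j+1}$ has rank $d$ almost surely. Jensen's
inequality gives $\log(k-2)\le\E\log\chi_k^2\le\log k$. By concavity of the
logarithm and the symmetry of $t$, we get
\begin{align*}
\E\log(\sin^2\vartheta+\|z'\|^2\cos^2\vartheta)&\ge
\cos^2\vartheta\;\E\log\|z'\|^2\ge-cd/r,\\
\E\log(1+\kappa t)&\ge\tfrac12\E\log(1-t^2)\ge-c/r .
\end{align*}
We may assume that exactly $j=\lfloor r/2\rfloor$ queries are made. Summing the
above bounds gives $\E[\tr S_j-\log\det S_j]\le cd$. The function
$\lambda-\log\lambda$ is positive and tends to infinity as $\lambda\to0$. By
Markov's inequality, with probability at least $9/10$ the matrix $S_j$ has at least
$d/2$ eigenvalues above an absolute constant $c_6>0$.

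On this event, there is a known $d\times(d/2)$ matrix $R$ with $\|R\|^2\le1/c_6$
such that $E_jR$ has orthonormal columns. By Lemma \ref{wishart}(a), conditionally
on the history,
\[
R^T(K-\widehat K)R=(r/d)(Z-Z_0),
\]
where $Z_0$ is fixed and $dZ^{-1}\sim{\cal W}_{d/2}(3d/2)$. Hence
$\|K-\widehat K\|_1\ge c_6(r/d)\|Z-Z_0\|_1$.

Let $Z'$ be an independent copy of $Z$. As $d\to\infty$, both matrices have norm at
most $c$ with probability tending to one, and by the Marchenko--Pastur theorem
their spectral distributions converge to a law with variance $\sigma^2>0$. By
orthogonal invariance and concentration on the orthogonal group,
$\|Z-Z'\|_F^2/(d/2)\to2\sigma^2$ in probability. Therefore
$\|Z-Z'\|_1\ge\|Z-Z'\|_F^2/\|Z-Z'\|>2c_7d$ with probability tending to one, for
some $c_7>0$. Since
\[
\Pr\{\|Z-Z_0\|_1\le c_7d\}^2\le\Pr\{\|Z-Z'\|_1\le2c_7d\},
\]
the probability on the left tends to zero uniformly in $Z_0$. The lemma follows
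with $c_3=c_6c_7$.
\end{proof}

\end{document}
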